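\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Coulomb gap in two dimensions]{The Coulomb gap in the two-dimensional Efros model
at every temperature and disorder strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Coulomb glass on the square lattice, with independent site energies as the only
source of disorder. For Gaussian site energies of any variance, and for a class of
log-concave laws, we prove that the density of states at energy $E$ and temperature $T\ge0$
is at most $(|E|+T)^{1-o(1)}$ in the limit of large volume.
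Up to the $o(1)$, this is the bound predicted by Efros and Shklovskii,
together with its thermal counterpart.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the distribution of single-particle energies in the lattice model
of the Coulomb glass introduced by Efros \cite{E}.
A configuration $n\in\{0,1\}^\Lambda$ on the square $\Lambda=\{1,\ldots,N\}^2$ has energy
\begin{equation}\label{ham}
H(n):=\sum_{i}(\phi_i+w_i)n_i+\frac12\sum_{i\ne j}\frac{(n_i-\nu)(n_j-\nu)}{|i-j|}.
\end{equation}
Here $\nu\in(0,1)$ is a constant background charge, and $w$ is a non-random potential with
$|w_i|\le w_0$, which includes the chemical potential. The $\phi_i$ are i.i.d.\ with density
\begin{equation}\label{law}
p=e^{-V},\qquad V\ \text{convex},\quad V'\ \text{Lipschitz}.
\end{equation}
All non-degenerate Gaussian laws are of this form.
Given $\phi$, we draw $n$ from the Gibbs measure at temperature $T$. For $T=0$ this is the
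uniform measure on ground states. The \emph{density of states} $\varrho$ is the density of the
single-particle energy
$$
E_i:=\phi_i+w_i+\sum_{j\ne i}\frac{n_j-\nu}{|i-j|}
$$
under the joint law $\mathbb P$ of $(\phi,n)$, with $i$ uniform in $\Lambda$.
The Fermi level is at $0$.

The following prediction is due to Efros and Shklovskii \cite{ES} for $T=0$.
For $T>0$ see \cite{LNSE} and \cite{MR}.
\vskip .1in

{\it In dimension $d=2,3$ and in large volume, the density of states has a Coulomb gap:
it is at most of order $(|E|+T)^{d-1}$ at energy $E$.}

\vskip .1in
The argument of \cite{ES} uses the fact that in a ground state
$E_j-E_i\ge|i-j|^{-1}$ whenever $i$ is occupied and $j$ is empty.
This yields the prediction if correlations between low-energy sites are neglected
(see \cite[Section III]{MW}). However, the inequality does not restrict two empty sites or two
occupied sites, and simulations show that low-energy sites of equal occupation do cluster \cite{DLR}.
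The gap has since been studied by self-consistent equations, by mean-field theory and numerically
(see \cite{E}, \cite{ESS}, \cite{MRD}, \cite{MR}, \cite{MP}).
We know of no published proof of the predicted bound for the model \eqref{ham}.

We prove it in the plane, with an arbitrarily small loss in the exponent.
The disorder may be arbitrarily weak, the background charge and the positions
of the sites are not random, and the temperature is arbitrary.

\begin{theorem}\label{T-main}
For every $\delta\in(0,1)$ there is a constant $C=C(\delta,V,\nu,w_0)$ such that,
for all $N\ge1$, all $T\ge0$ and almost all $E\in\mathbb R$,
$$
\varrho(E)\le C\,\bigl(|E|+T+N^{-1}\bigr)^{1-\delta}.
$$
\end{theorem}

We deduce this from a local statement, which rules out large clusters of low-energy sites.

\begin{theorem}\label{T-loc}
For all $\delta,P>0$ there is a constant $C=C(\delta,P,V,\nu,w_0)$ such that,
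for all $N\ge1$, $\varepsilon\in(0,1/2]$, $T\in[0,\varepsilon]$
and every disc $\mathcal D$ of radius $1/\varepsilon$,
$$
\mathbb P\Bigl(\#\{i\in\Lambda\cap\mathcal D\colon |E_i|\le\varepsilon\}>\varepsilon^{-\delta}\Bigr)
\le C\varepsilon^{P}.
$$
\end{theorem}

The idea of the proof is as follows. If an electron can be added at $i$ at almost no cost,
then the rest of the system is almost stable under the Coulomb field of $i$.
This observation underlies the polaron picture in \cite{E}.
We may therefore shift the disorder along this field with almost no relaxation,
which raises the energies of nearby sites.
(For shifts of the disorder combined with concavity of the free energy, compare \cite{AW}.)
The site $i$ depends on the disorder, and a union bound over it costs too much.
Proposition \ref{key} reduces this cost to a logarithmic one. It gives an inequality
between probabilities at two energy scales, which we iterate.

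We prove upper bounds only. The uniform law of $\phi_i$, common in simulations,
does not satisfy \eqref{law}. We do not obtain the quadratic bound predicted for $d=3$,
where the estimate \eqref{l2} below fails.

\section{Definitions, notation, and known facts}

Let $J_{ij}=|i-j|^{-1}$ for $i\ne j$ and $J_{ii}=0$. We write $J_i$ for the $i$-th column of $J$,
$e_i$ for the $i$-th basis vector, and $|\cdot|$ for Euclidean norms.
For $x\in\mathbb R^\Lambda$ put
$$
H_x(n):=x\cdot n+\tfrac12\,n\cdot Jn,\qquad E_i(n,x):=x_i+J_i\cdot n .
$$
Up to an additive constant, \eqref{ham} equals $H_x$ with $x=\phi+w-\nu J\mathbf 1$.
The law of this vector $x$ is denoted by $\gamma_w$.
If $n_i=0$, then $H_x(n+e_i)=H_x(n)+E_i(n,x)$.

For a probability measure $\pi$ on configurations, with expectation $\langle\cdot\rangle_\pi$, let
$$
\Phi_x(\pi):=\langle H_x\rangle_\pi+T\sum_n\pi(n)\ln\pi(n).
$$
The \emph{free energy} of a non-empty set $\Omega$ of configurations is the minimum of $\Phi_x(\pi)$
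over all $\pi$ supported on $\Omega$. It is concave in $x$.
By the Gibbs variational principle, the minimum is attained at the Gibbs measure on $\Omega$
and equals $-T\ln\sum_{n\in\Omega}e^{-H_x(n)/T}$, or $\min_\Omega H_x$ if $T=0$.

\begin{definition}
Fix a site $o$, and let $\mathcal F(x)$ be the free energy of $\{n_o=0\}$.
For $\pi$ supported on this set, let
$$
D(\pi,x):=\Phi_x(\pi)-\mathcal F(x).
$$
If a site $k$ is empty $\pi$-almost surely, $\pi^k$ denotes the image of $\pi$ under $n\mapsto n+e_k$.
\end{definition}

The function $D(\pi,\cdot)$ is non-negative and convex, and any two such functions differ by an
affine function. For $k\ne o$ we have
\begin{equation}\label{add}
D(\pi^k,x)-D(\pi,x)=x_k+\langle J_k\cdot n\rangle_\pi .
\end{equation}

We use two elementary estimates. First, uniformly in $N$,
\begin{equation}\label{l2}
|J_i-J_o|^2\le C\ln(2+|i-o|).
\end{equation}
Indeed, the sites with $|k-i|\le2|i-o|$ contribute a logarithm,
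and for the others $|J_{ik}-J_{ok}|\le 2|i-o|\,|k-i|^{-2}$.
Second, if $c_V$ is the Lipschitz constant of $V'$, then
$p(u)^2/p(u+s)\le e^{c_Vs^2}p(u-s)$. So the density $\mathbf p$ of $\gamma_w$ satisfies
\begin{equation}\label{shift}
\int\frac{\mathbf p(x)}{\mathbf p(x+h)}\,\gamma_w(dx)\le e^{c_V|h|^2},\qquad h\in\mathbb R^\Lambda .
\end{equation}

Besides the minimum principle and Harnack's inequality in $\mathbb R^3$,
we need the Pr\'ekopa--Leindler inequality (see \cite{G}) in the following form.

\begin{theorem}\label{PL}
Let $\gamma$ be a measure on a Euclidean space with a log-concave density, and let $\kappa\in(0,1)$.
If non-negative Borel functions satisfy
$u((1-\kappa)x+\kappa y)\ge u_0(x)^{1-\kappa}u_1(y)^\kappa$ for all $x,y$, then
$$
\int u\,d\gamma\ge\Bigl(\int u_0\,d\gamma\Bigr)^{1-\kappa}\Bigl(\int u_1\,d\gamma\Bigr)^{\kappa}.
$$
\end{theorem}

\section{Proofs of Theorems \ref{T-main} and \ref{T-loc}}

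Positive constants $c,C$ may change from line to line.
They never depend on $N$, $T$ or $\varepsilon$.

\subsection{Shifts that depend on the point}

In the next proof we prescribe the masses of the cells of a polyhedral partition
by convex minimization, as in \cite{AHA}. We then interpolate between two partitions,
in the spirit of \cite{Mc}.

\begin{proposition}\label{key}
Let $\gamma=\gamma_w$, $b,L\ge1$ and $K\ge4L$. Let $\mathcal H\subset\mathbb R^\Lambda$ consist of at most
$e^L$ vectors of norm at most $1$. Let $F\colon\mathbb R^\Lambda\to\mathbb R$ be convex.
Let $(\Psi_\ell)$ be a family of non-negative functions such that each $\Psi_\ell-F$ is affine,
and put $\Psi:=\inf_\ell\Psi_\ell$. Let $g\ge0$ be a function such that $g-F$ is concave.

Let $B$ be the set of all $x$ for which there is $h\in\mathcal H$ with
\begin{equation}\label{cond}
\begin{gathered}
g(x)\le1,\qquad g(x+h)\ge K,\qquad \Psi(x+h)<b,\\
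\Psi_\ell(x)\le2\Psi_\ell(x+h)+b\quad\text{for all }\ell .
\end{gathered}
\end{equation}
Then, with $C=C(b,V)$,
$$
\gamma(B)\le C\,\frac LK\,\gamma(\Psi<L)+Ce^{-L}.
$$
\end{proposition}

\begin{proof}
We may assume that $\gamma(B)\ge e^{-L}$. By \eqref{shift} and Markov's inequality,
outside a set of measure $e^{-L}/4$ we have
\begin{equation}\label{ratio}
\mathbf p(x+h)\ge\tfrac14e^{-c_V-2L}\,\mathbf p(x)\quad\text{for all }h\in\mathcal H .
\end{equation}
Hence there are disjoint compact sets $B_h$, $h\in\mathcal H$, such that
\eqref{cond} (with this $h$) and \eqref{ratio} hold on $B_h$,
and their union $B'$ has measure at least $\gamma(B)/2$.
Put $y(x):=x+h$ on $B_h$.

The compact set $y(B')$ is covered by finitely many of the open sets $\{\Psi_\ell<b\}$.
We keep only these indices, and among functions that differ by a constant we keep only the smallest.
For a vector $\xi=(\xi_\ell)$ let $U_\ell(\xi)$ be the set where $\Psi_\ell+\xi_\ell$ is minimal.
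For every $\xi$ these cells cover the space and overlap in null sets.

Split $B'$ into Borel sets $B^\ell$ such that $Y^\ell:=y(B^\ell)\subset U_\ell(0)$.
Put $q_\ell:=\gamma(B^\ell)/\gamma(B')$ and discard the indices with $q_\ell=0$.
This only enlarges the remaining cells.
We have $\Psi_\ell\le b$ on $Y^\ell$ and $\Psi_\ell\le3b$ on $B^\ell$.
Some $B_h$ carries at least a fraction $e^{-L}$ of the measure of $B^\ell$,
so \eqref{ratio} and $\gamma(B')\ge e^{-L}/2$ give
\begin{equation}\label{tips}
\gamma(Y^\ell)\ge e^{-CL}q_\ell .
\end{equation}

Now minimize the continuously differentiable function
$$
Z(\xi):=\int\exp\bigl(-\min_\ell(\Psi_\ell+\xi_\ell)\bigr)\,d\gamma
$$
on the hyperplane $\sum_\ell q_\ell\xi_\ell=0$.
A minimizer $\xi$ exists, because $Z(\xi)\ge e^{-\xi_\ell}\int e^{-\Psi_\ell}d\gamma$ for each $\ell$
and $\min_\ell\xi_\ell\to-\infty$ as $|\xi|\to\infty$ on the hyperplane.
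Let $f$ be the integrand at the minimizer and let $Z=\int f\,d\gamma$.
The Lagrange condition and comparison with $\xi=0$ give
\begin{equation}\label{lagr}
\int_{U_\ell(\xi)}f\,d\gamma=q_\ell Z,\qquad Z\le Z_1:=\gamma(\Psi<L)+e^{-L}.
\end{equation}

Put $\kappa:=2/K$ and $f_\kappa:=\exp\bigl(-\min_\ell(\Psi_\ell+(1-\kappa)\xi_\ell)\bigr)$.
Since $\Psi_\ell\ge0$, we have $f_\kappa\le f^{1-\kappa}$, and therefore
\begin{equation}\label{upper}
\int f_\kappa\,d\gamma\le Z^{1-\kappa}.
\end{equation}
Let $x\in U_\ell(\xi)$, $y\in Y^\ell$ and $z=(1-\kappa)x+\kappa y$.
The differences $\Psi_\ell-\Psi_{\ell'}$ are affine, so $z\in U_\ell((1-\kappa)\xi)$.
With $\Delta:=(1-\kappa)F(x)+\kappa F(y)-F(z)\ge0$ we get
$$
f_\kappa(z)=f(x)^{1-\kappa}e^{-\kappa\Psi_\ell(y)}e^{\Delta}.
$$
The concavity of $g-F$ gives
$$
g(z)\ge(1-\kappa)g(x)+\kappa g(y)-\Delta\ge2-\Delta .
$$
Thus $g(z)\le1$ forces $\Delta\ge1$.
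Let $\omega$ equal $e^{-1}$ on $\{g\le1\}$ and $1$ elsewhere. In all cases,
$\omega(z)f_\kappa(z)\ge f(x)^{1-\kappa}e^{-\kappa b}$.
By Theorem \ref{PL}, \eqref{tips} and \eqref{lagr},
$$
\int_{U_\ell((1-\kappa)\xi)}\omega f_\kappa\,d\gamma
\ge(q_\ell Z)^{1-\kappa}\bigl(e^{-b}\gamma(Y^\ell)\bigr)^\kappa
\ge q_\ell Z^{1-\kappa}(1-C\kappa L).
$$
Summing over $\ell$ and subtracting from \eqref{upper}, we obtain
$$
(1-e^{-1})\int_{\{g\le1\}}f_\kappa\,d\gamma\le C\kappa L\,Z^{1-\kappa}.
$$
On the other hand, $B'\subset\{g\le1\}$, and Jensen's inequality gives
$$
\int_{B'}f_\kappa\,d\gamma\ge e^{-3b}\gamma(B')\sum_\ell q_\ell e^{-(1-\kappa)\xi_\ell}\ge e^{-3b}\gamma(B').
$$
It remains to note that $Z^{1-\kappa}\le e^{\kappa L}Z_1\le2Z_1$.
\end{proof}

\subsection{Stability under the field of one site}

We begin with a lattice form of the minimum principle.

\begin{lemma}\label{min}
There is an absolute constant $C$ with the following property.
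For $v\in[-1,1]^\Lambda$ and $i\in\Lambda$, either $(Jv)_i\ge-C$,
or $(Jv)_i\ge(Jv)_k-C$ for some $k$ with $v_k<0$.
\end{lemma}

\begin{proof}
Regard $\Lambda$ as a subset of $\mathbb R^3$ and put $W(z):=\sum_kv_k/\max(|z-k|,1/4)$.
This function is continuous, tends to $0$ at infinity, and satisfies $|W(i)-(Jv)_i|\le4$.
So we may assume that its minimum $W_0$ is negative.
The function $W$ is superharmonic away from the spheres $|z-k|=1/4$ with $v_k<0$.
Hence the minimum is attained at a point $z_0$ of one of these spheres, with centre $k$ say.

Remove the $k$-th term from $W$. The resulting function $\widetilde W$ is harmonic in the ball
$|z-k|<3/4$. It satisfies $\widetilde W\ge W_0$ and $\widetilde W(z_0)\le W_0+4$.
By Harnack's inequality, $(Jv)_k=\widetilde W(k)\le W_0+C\le(Jv)_i+C+4$.
\end{proof}

\begin{lemma}\label{pin}
Let $T\le1$, $i\ne o$ and $a>0$. For all $x$ outside a set of $\gamma_w$-measure at most $Ce^{-ca}$,
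every $\pi$ supported on $\{n_o=n_i=0\}$ satisfies
$$
D(\pi,x+J_i+ae_i)\le D(\pi^i,x)+T.
$$
The constants depend only on $V$, $\nu$ and an upper bound for $\max_k|w_k|$.
\end{lemma}

\begin{proof}
Let $\mathcal F^i$ be the free energy of $\{n_o=n_i=0\}$, and let $z=x+J_i+ae_i$. Then
$$
\Phi_z(\pi)=\Phi_x(\pi^i)-x_i,\qquad \mathcal F^i(x+J_i)\ge\mathcal F(x)-x_i .
$$
At the point $z$, the parts $n_i=0$ and $n_i=1$ of $\{n_o=0\}$ have free energies
$\mathcal F^i(x+J_i)$ and $x_i+a+\mathcal F^i(x+2J_i)$.
If the second is at least the first, then $\mathcal F(z)\ge\mathcal F^i(x+J_i)-T\ln2$,
and the assertion follows.

Let $\langle\cdot\rangle$ be the Gibbs expectation for $H_{x+2J_i}$ on $\{n_o=n_i=0\}$,
and write $E_k=E_k(n,x)$. By the variational principle,
$$
x_i+\mathcal F^i(x+2J_i)-\mathcal F^i(x+J_i)\ge\langle E_i\rangle .
$$
By the inequalities of Jensen and Markov, it therefore suffices to prove that
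\begin{equation}\label{expm}
\int\langle e^{-cE_i}\rangle\,d\gamma_w\le C .
\end{equation}

Let $A\ge1$. Put $\eta_i:=0$ and $\eta_j:=\min(1-\nu,A/|j-i|)$ for $j\ne i$.
We claim that, for $k\in\Lambda\setminus\{i\}$ and $\rho=|k-i|$,
\begin{equation}\label{barrier}
(J\eta)_i-(J\eta)_k\ge c_0A\ln\rho-C(A,\nu),
\end{equation}
where $c_0>0$ is absolute. For $0<|j-i|\le\rho/3$ we have $J_{ij}-J_{kj}\ge1/(2|j-i|)$.
The square $\Lambda$ contains the lattice points of a quarter of the disc $|j-i|\le\rho/3$,
so these sites contribute at least $c_0A\ln\rho-C(A,\nu)$.
The sites with $\rho/3<|j-i|\le2\rho$ have $\eta_j\le3A/\rho$ and contribute at least $-CA$.
So do the remaining sites, for which $|J_{ij}-J_{kj}|\le2\rho|j-i|^{-2}$. This proves \eqref{barrier}.

Apply Lemma \ref{min} to the vector with $v_o=v_i=0$ and $v_k=n_k-\nu-\eta_k$ otherwise.
Here $v_k<0$ only if $k\notin\{o,i\}$ and $n_k=0$. Moreover,
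$E_k=\phi_k+(Jv)_k+(J\eta)_k+O(1)$ for all $k$.
Together with \eqref{barrier}, this gives, for $c\in(0,1]$,
$$
e^{-cE_i}\le Ce^{-c\phi_i}\Bigl(1+\sum_{k\ne o,i}|k-i|^{-cc_0A}\,e^{c\phi_k}\,
\mathbf 1_{\{n_k=0\}}e^{-cE_k}\Bigr).
$$
Put $E_k'=E_k+2J_{ik}$. If $E'_k<0$, the conditional probability that $n_k=0$, given the other
occupation numbers, is at most $e^{E_k'/T}\le e^{cE_k'}$ (and is $0$ if $T=0$).
Hence $\langle\mathbf 1_{\{n_k=0\}}e^{-cE_k}\rangle\le e^2$.
Since $p$ is log-concave, we can fix $c$ with $\mathbb Ee^{c|\phi_k|}<\infty$.
Choosing $A$ with $cc_0A\ge3$, we get \eqref{expm}.
\end{proof}

\subsection{The geometry of a cluster}

Fix $\delta\in(0,1)$ and an integer $M\ge1$, and set
\begin{gather*}
\sigma:=\lceil3/\delta\rceil,\qquad m:=2\sigma+2,\qquad \tau:=\delta/(8m),\\
K:=\lceil\varepsilon^{-\tau}\rceil,\qquad Q:=K^\sigma,\qquad
R:=\varepsilon^{-1+\delta},\qquad L:=\ln^2(1/\varepsilon).
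\end{gather*}
From now on constants may depend on $\delta,M,V,\nu,w_0$.
We assume that $\varepsilon$ is small in terms of these parameters and that $T\le\varepsilon$.
Note that $K^{m+1}Q\le C\varepsilon^{-\delta/4}$. Fix a disc $\mathcal D_0$ of radius $R$.

A \emph{frame} consists of a site $o\in\mathcal D_0$,
numbers $1\le r\le r_1\le\min(2Qr,2R)$, and non-empty sets $A_1,\ldots,A_M\subset\Lambda$
of diameter at most $2r$, such that the sets $\{o\},A_1,\ldots,A_M$
are at mutual distance at least $10Kr_1$. We put
$$
G_a:=\{i\in\Lambda\cap\mathcal D_0\colon 2r\le\dist(i,A_a)\le r_1\}.
$$
A \emph{pattern} in this frame consists of sites $j_a\in A_a$ and $r$-separated sets $I_a\subset G_a$,
for $a=1,\ldots,M$. Its sites are $o$, the $j_a$ and the elements of the $I_a$.

\begin{lemma}\label{geom}
There is a collection of at most $C\varepsilon^{-6}Q^{2M}$ frames with the following property.
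Every $S\subset\Lambda\cap\mathcal D_0$ with $\#S>\varepsilon^{-\delta}$ contains the sites of a pattern
with $\#I_1=\ldots=\#I_M=m$ in one of these frames.
\end{lemma}

\begin{proof}
Enclose $\mathcal D_0$ in a half-open square whose side is a power of $Q$
not exceeding $4RQ\le1/\varepsilon$. Divide it into $Q^2$ equal squares,
and continue down to side $1$. If every square had at most $Q^\delta$ children meeting $S$,
we would have $\#S\le\varepsilon^{-\delta}$. So some square, of side $Qr$ say, has at least
$Q^\delta\ge K^3$ such children. Sorting them by their coordinates modulo $6$,
we find in this square a $5r$-separated set $S'\subset S$ with $\#S'\ge K^3/36$.

For $j\in S'$ let $\rho(j)$ be the distance to its $m$-th nearest neighbour in $S'$.
Then $5r\le\rho(j)\le\min(2Qr,2R)$. By the dyadic pigeonhole principle, there are
a value $r_1$ of $\rho$ and a set $S''\subset S'$ of at least $cK^3/\ln K$ points
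on which $r_1/2<\rho\le r_1$.
A set of diameter $r_1/2$ contains at most $m$ points of $S''$.
So a disc of radius $12Kr_1$ contains at most $CK^2$ of them.
We can therefore choose $o,j_1,\ldots,j_M\in S''$ at mutual distance at least $12Kr_1$.

Let $A_a$ be the set of sites in the child containing $j_a$, and let $I_a$ consist of $m$
nearest neighbours of $j_a$ in $S'$. This is a pattern in a frame.
There are at most $C\varepsilon^{-2}$ choices for each of $o$, $r_1$ and the square of side $Qr$,
and then at most $Q^{2M}$ choices for the sets $A_a$.
\end{proof}

\subsection{An inequality between two energy scales}

Fix a frame, and define $\mathcal F$ and $D$ using its site $o$.
For $s=0,\ldots,Mm$ let $k_a(s)$ be the number of integers in $[1,s]$ congruent to $a$ modulo $M$.
The parameters of stage $s$ are
$$
t_a:=\varepsilon L^{s+2}K^{k_a(s)},\qquad t:=\min_at_a,\qquad
t^*:=2\varepsilon L^{s+2}K^mQ,\qquad \zeta:=2^{-s}.
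$$
An \emph{$s$-label} is a pattern with $\#I_a=m-k_a(s)$ for all $a$, together with a probability
measure $\pi$ under which all sites of the pattern are empty.
Let $\mathcal B_s$ be the closed set of all $x$ for which some $s$-label satisfies
\begin{equation}\label{event}
\begin{gathered}
D(\pi,x)\le t,\qquad D(\pi^{j_a},x)\le t_a\quad(1\le a\le M),\\
D(\pi^k,x)\le t^*\quad(k\in I_1\cup\ldots\cup I_M),\qquad D(\pi,x+\zeta J_o)\le t^*.
\end{gathered}
\end{equation}
Let $\beta_s$ be the supremum of $\gamma_w(\mathcal B_s)$ over all $w$ with $\max_k|w_k|\le w_0+s$.

\begin{lemma}\label{step}
For $0\le s<Mm$ we have $\beta_s\le C(L/K)\beta_{s+1}+Ce^{-L}$.
\end{lemma}

\begin{proof}
All parameters below are those of stage $s$. Let $a\equiv s+1\pmod M$.
Then $t_a=t$ and $k_a(s)\le m-1$. The choice of parameters gives
\begin{equation}\label{small}
Ktr_1/r\le t^*,\qquad Kr_1t^*\le\varepsilon^{\delta/2}.
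\end{equation}
Put $\Theta:=2Ktr_1$, so that $\Theta\le2\varepsilon^{\delta/2}$. For $i\in G_a$ put
$$
\theta_i:=Kt\dist(i,A_a)\le\Theta/2,\qquad u_i:=J_i+L^2e_i,\qquad h_i:=\theta_i(u_i-J_o).
$$
By \eqref{l2}, $|h_i|\le1$. The set $\mathcal H:=\{h_i\colon i\in G_a\}$ has at most $e^L$ elements.

We now define the functions to which Proposition \ref{key} will be applied.
Let $t'_a:=Kt$, and let $t'_{a'}:=t_{a'}$ for $a'\ne a$.
For an $(s+1)$-label $\ell$ with measure $\tilde\pi$, sites $\tilde\jmath_{a'}$ and sets $\tilde I_{a'}$, let
$$
\Psi_\ell(z):=\frac{D(\tilde\pi,z)}{t}+\sum_{a'=1}^M\frac{D(\tilde\pi^{\tilde\jmath_{a'}},z)}{t'_{a'}}
+\sum_{k\in\bigcup\tilde I_{a'}}\frac{D(\tilde\pi^k,z)}{t^*}
+\frac{D(\tilde\pi,z+\frac\zeta2J_o)}{t^*}.
$$
This differs by an affine function from the convex function
$$
F(z):=-\alpha\mathcal F(z)-\mathcal F(z+\tfrac\zeta2J_o)/t^*,
$$
where $\alpha\ge1/t$ does not depend on $\ell$. By \eqref{event}, $\{\Psi<L\}\subset\mathcal B_{s+1}$.
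Let
$$
g(z):=\frac1{6t}\min\bigl[D(\tilde\pi,z)+D(\tilde\pi^k,z)\bigr],
$$
where the minimum is over $k\in A_a$ and over $\tilde\pi$ supported on $\{n_o=n_k=0\}$.
The function $g+\mathcal F/(3t)$ is a minimum of affine functions, so $g-F$ is concave.

Fix $w$ with $\max_k|w_k|\le w_0+s$. Outside a set of $\gamma_w$-measure at most $e^{-L}$,
the conclusion of Lemma \ref{pin} holds for all the vectors $u_i$, $i\in G_a$.
Let $x\in\mathcal B_s$ lie outside this set. Take an $s$-label satisfying \eqref{event} and a site $i\in I_a$.
Then $D(\pi,x+u_i)\le2t^*$. Put
$$
z_\lambda:=x+\Theta J_o+\lambda h_i=x+(\Theta-\lambda\theta_i)J_o+\lambda\theta_iu_i,
\qquad 0\le\lambda\le2 .
$$
We will verify \eqref{cond} for the point $z_0$ and the shift $h_i$,
with $K/30$ in place of $K$ and with $b:=6(Mm+M+2)$.

\emph{Comparison of $z_0$ and $z_1$.}
The point $z_\lambda$ is a convex combination of $x$, $x+\zeta J_o$ and $x+u_i$,
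in which the last two points have weights at most $\Theta/\zeta$ and $\Theta$.
The point $z_\lambda+\frac\zeta2J_o$ is also a convex combination of these three points.
By \eqref{small}, $\Theta t^*\le2\varepsilon^{\delta/2}t$. Hence, by convexity,
\begin{equation}\label{flat}
D(\pi,z_\lambda)\le2t,\qquad D(\pi,z_\lambda+\tfrac\zeta2J_o)\le2t^*.
\end{equation}
For any $\tilde\pi$ on $\{n_o=0\}$, the function
$\varphi(\lambda):=D(\tilde\pi,z_\lambda)-D(\pi,z_\lambda)$ is affine and is at least $-2t$ on $[0,2]$.
Since $\varphi(0)=2\varphi(1)-\varphi(2)$ and $\varphi(1)\le D(\tilde\pi,z_1)$, it follows that
\begin{equation}\label{compare}
D(\tilde\pi,z_0)\le2D(\tilde\pi,z_1)+4t,\qquad |\varphi'|\le D(\tilde\pi,z_1)+2t .
\end{equation}
The same holds on the segment translated by $\frac\zeta2J_o$, with $t^*$ in place of $t$.
The sum $\Psi_\ell$ has at most $b/6$ terms, and all its denominators are at least $t$.
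Hence $\Psi_\ell(z_0)\le2\Psi_\ell(z_1)+b$ for all $\ell$.

\emph{The lower bound for $g(z_1)$.}
For $k\in A_a$ we have $|i-k|\le2\dist(i,A_a)$ and $|o-k|\ge4\dist(i,A_a)$.
So the $k$-th coordinate of $h_i$ is at least $Kt/4$.
By \eqref{add}, this coordinate is the difference of the slopes $\varphi'$ for $\tilde\pi^k$
and for $\tilde\pi$. Thus \eqref{compare} gives $Kt/4\le6t\,g(z_1)+4t$, and so $g(z_1)\ge K/30$.

\emph{The upper bounds for $g(z_0)$ and $\Psi(z_1)$.}
Let $k\notin\{o,i\}$ be a site of the pattern. Then $\Theta J_{ok}\le t$, so \eqref{add} and \eqref{flat} give
$$
D(\pi^k,z_0)\le D(\pi^k,x)+3t,\qquad D(\pi^k,z_1)\le D(\pi^k,x)+3t+\theta_iJ_{ik}.
$$
The first bound with $k=j_a$, together with \eqref{flat}, yields $g(z_0)\le1$.
In the second bound, $\theta_iJ_{ik}$ is at most $Kt$ for $k=j_a$,
at most $t^*$ for $k\in I_a$ by \eqref{small}, and at most $t$ for the other sites.
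Removing $i$ from $I_a$ therefore produces an $(s+1)$-label $\ell$
for which every term of $\Psi_\ell(z_1)$ is at most $5$. Hence $\Psi(z_1)<b$.

We have shown that $x+\Theta J_o$ belongs to the set $B$ of Proposition \ref{key}.
The vector $\Theta J_o$ does not depend on $x$, and translation by it takes $\gamma_w$ to $\gamma_{w'}$,
where $w'=w+\Theta J_o$ satisfies $\max_k|w'_k|\le w_0+s+1$. Consequently,
$$
\gamma_w(\mathcal B_s)\le\gamma_{w'}(B)+e^{-L}\le C\frac LK\,\gamma_{w'}(\mathcal B_{s+1})+Ce^{-L}.
\qedhere
$$
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{T-loc}]
It suffices to treat small $\varepsilon$. Iterating Lemma \ref{step} and using $\beta_{Mm}\le1$,
we get, for every frame,
\begin{equation}\label{b0}
\gamma_w(\mathcal B_0)\le C(L/K)^{Mm}.
\end{equation}

Let $\mu_x$ and $\mathcal F_\Lambda(x)$ be the Gibbs measure and the free energy of $\{0,1\}^\Lambda$.
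Fix a pattern with all $\#I_a=m$. Let $\mathcal A$ be the set of configurations in which every site $k$ of
the pattern is empty and has $|E_k(n,x)|\le\varepsilon$.
We claim that $\mu_x(\mathcal A)\ge e^{-L}$ implies $x\in\mathcal B_0$.
Indeed, $\pi:=\mu_x(\,\cdot\mid\mathcal A)$ satisfies
$$
\Phi_x(\pi)=\mathcal F_\Lambda(x)-T\ln\mu_x(\mathcal A)\le\mathcal F_\Lambda(x)+\varepsilon L,
$$
and $\Phi_x(\pi^k)\le\Phi_x(\pi)+\varepsilon$ for every site $k$ of the pattern, including $o$. Also,
$$
\mathcal F(x)\ge\mathcal F_\Lambda(x),\qquad \mathcal F(x+J_o)\ge\mathcal F_\Lambda(x)-x_o,\qquad
\Phi_{x+J_o}(\pi)=\Phi_x(\pi^o)-x_o .
$$
So for $s=0$ all left-hand sides in \eqref{event} are at most $\varepsilon(L+1)\le\varepsilon L^2$.
This proves the claim.

The frames of Lemma \ref{geom} carry at most $\varepsilon^{-C}$ such patterns.
By that lemma, the claim and \eqref{b0}, the probability that $\mathcal D_0$ contains more than
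$\varepsilon^{-\delta}$ empty sites with $|E_k|\le\varepsilon$ is at most
$$
C\varepsilon^{-6}Q^{2M}(L/K)^{Mm}+\varepsilon^{-C}e^{-L}
= C\varepsilon^{-6}L^{Mm}K^{-2M}+\varepsilon^{-C}e^{-L}.
$$
For $M\ge(P+8)/\tau$ this is $O(\varepsilon^{P+2})$.

The substitution $(n,\nu,\phi,w)\mapsto(\mathbf 1-n,1-\nu,-\phi,-w)$ changes \eqref{ham} by a
constant, reverses the signs of all $E_k$ and preserves condition \eqref{law}.
So the same bound holds for occupied sites.
Finally, $\mathcal D$ is covered by $C\varepsilon^{-2\delta}$ discs of radius $R$.
This proves the theorem with $4\delta$ in place of $\delta$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-main}]
Fix $i$ and write $E_i=\phi_i+c_n$, where $c_n$ depends only on $n$.
Let $\psi_n(u)$ be the Gibbs probability of $n$ when $\phi_i=u$ and the other site energies are fixed.
The part of the law of $E_i$ that comes from $\{n_i=0\}$ has density
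$$
\varrho_i^0(E)=\mathbb E\sum_{n\colon n_i=0}p(E-c_n)\,\psi_n(E-c_n).
$$
For $n_i=0$ the function $\psi_n$ is non-decreasing, and the limits $\psi_n(+\infty)$
have sum at most $1$. In particular, $\varrho_i^0\le\sup p$.

Let $\varepsilon\in(0,1)$ and $0\le s\le\varepsilon$. By \eqref{law}, we have
$p(u)\le Cp(u+s)$ for $|u|\le1/\varepsilon$, and $p(u)\le Ce^{-c/\varepsilon}$ for other $u$. Hence
$$
\varrho^0_i(E)\le C\varrho_i^0(E+s)+Ce^{-c/\varepsilon}.
$$
The part that comes from $\{n_i=1\}$ obeys the same bounds with $E-s$ in place of $E+s$.

Now take $\varepsilon:=|E|+T+N^{-1}$. Since $\varrho\le2\sup p$, we may assume that $\varepsilon\le1/4$.
Averaging over $s$ and $i$, we obtain
$$
\varrho(E)\le\frac{C}{\varepsilon N^2}\,\mathbb E\,\#\{i\in\Lambda\colon|E_i|\le2\varepsilon\}
+Ce^{-c/\varepsilon}.
$$
The square $\Lambda$ is covered by $C(\varepsilon N)^2$ discs of radius $1/(2\varepsilon)$.
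By Theorem \ref{T-loc} with $P=2$, each of them contributes at most $C\varepsilon^{-\delta}$
to the expectation. Thus $\varrho(E)\le C\varepsilon^{1-\delta}$.
\end{proof}

\section{Applications}

We end with two consequences at low temperature. The first bounds the rate of single-site
changes in equilibrium. Without the interaction this rate would be of order $T$.

\begin{corollary}
Let $\delta\in(0,1)$ and $T\ge N^{-1}$. Choose a site uniformly and resample its occupation number
from its conditional Gibbs law. The probability that the configuration changes is at most
$CT^{2-\delta}$, where $C=C(\delta,V,\nu,w_0)$.
\end{corollary}

\begin{proof}
The energy $E_i$ does not depend on $n_i$. Given $\phi$ and the other occupation numbers,
the old and new values of $n_i$ differ with probability $1/(2\cosh^2(E_i/2T))\le2e^{-|E_i|/T}$.
By Theorem \ref{T-main}, the probability of a change is at most
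$$
C\int_{\mathbb R}(|E|+T)^{1-\delta}e^{-|E|/T}\,dE\le CT^{2-\delta}.\qedhere
$$
\end{proof}

The second concerns the balance between the length and the activation energy of a hop,
which leads in \cite{ES} to the law $\exp(-(T_0/T)^{1/2})$ for the conductivity.
We obtain the exponent $1/2$ as a lower bound for this static barrier,
and make no claim about the conductivity itself.

\begin{corollary}
Let $\delta,P>0$, $T\in(0,1/4]$ and $z\in\mathbb R^2$. The following holds with probability at least
$1-CT^P$, where $C=C(\delta,P,V,\nu,w_0)$. Every sequence of sites $i_0,\ldots,i_l$
with $|i_0-z|\le\frac12T^{-1/2}$ and $|i_l-z|>T^{-1/2}$ satisfies
$$
\max_{0\le k<l}\Bigl(|i_{k+1}-i_k|+\frac{|E_{i_k}|}{T}\Bigr)\ge T^{-1/2+\delta}.
$$
\end{corollary}

\begin{proof}
Put $\varepsilon:=T^{1/2}$ and let $\mathcal D$ be the disc of radius $1/\varepsilon$ about $z$.
A sequence violating the bound visits at least $\frac12T^{-\delta}=\frac12\varepsilon^{-2\delta}$
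distinct sites before it first leaves $\mathcal D$, and all of them have $|E_i|\le\varepsilon$.
For small $T$ this number exceeds $\varepsilon^{-\delta}$, so the assertion follows from Theorem \ref{T-loc}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman, J. Wehr,
Rounding effects of quenched randomness on first-order phase transitions,
Comm. Math. Phys. 130 (1990), 489--528.

\bibitem{AHA} F. Aurenhammer, F. Hoffmann, B. Aronov,
Minkowski-type theorems and least-squares clustering,
Algorithmica 20 (1998), 61--76.

\bibitem{DLR} J.\,H. Davies, P.\,A. Lee, T.\,M. Rice,
Properties of the electron glass,
Phys. Rev. B 29 (1984), 4260--4271.

\bibitem{E} A.\,L. Efros,
Coulomb gap in disordered systems,
J. Phys. C 9 (1976), 2021--2030.

\bibitem{ES} A.\,L. Efros, B.\,I. Shklovskii,
Coulomb gap and low temperature conductivity of disordered systems,
J. Phys. C 8 (1975), L49--L51.

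\bibitem{ESS} A.\,L. Efros, B. Skinner, B.\,I. Shklovskii,
Coulomb gap in the one-particle density of states in three-dimensional systems with localized electrons,
arXiv:1105.1712.

\bibitem{G} R.\,J. Gardner,
The Brunn--Minkowski inequality,
Bull. Amer. Math. Soc. 39 (2002), 355--405.

\bibitem{LNSE} E.\,I. Levin, V.\,L. Nguyen, B.\,I. Shklovskii, A.\,L. Efros,
Coulomb gap and hopping electric conduction. Computer simulation,
Sov. Phys. JETP 65 (1987), 842.

\bibitem{Mc} R.\,J. McCann,
A convexity principle for interacting gases,
Adv. Math. 128 (1997), 153--179.

\bibitem{MRD} A. M\"obius, M. Richter, B. Drittler,
Coulomb gap in two- and three-dimensional systems: simulation results for large samples,
Phys. Rev. B 45 (1992), 11568.

\bibitem{MR} A.\,A. Mogilyanskii, M.\,E. Raikh,
Self-consistent description of Coulomb gap at finite temperatures,
Sov. Phys. JETP 68 (1989), 1081.

\bibitem{MP} M. M\"uller, S. Pankov,
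Mean field theory for the three-dimensional Coulomb glass,
arXiv:cond-mat/0611021.

\bibitem{MW} M. M\"uller, M. Wyart,
Marginal stability in structural, spin and electron glasses,
arXiv:1406.7669.

\end{thebibliography}

\end{document}
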